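\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{theorem}
\newcommand{\VC}{\mathcal{VC}}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\Wl}{\mathrm W^*_{leq}(\F_2)}
\newcommand{\ME}{\mathrm{ME}_{leq}(\F_2)}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Vanishing cohomology beyond treeable groups]{Vanishing cohomology for cocycle actions on II$_1$ factors, beyond treeable groups}
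\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Popa proved that the class $\VC$, of countable groups all of whose free cocycle actions on II$_1$ factors can be untwisted, contains the amenable groups and their free products amalgamated over a finite group. We prove that $\VC$ also contains all countable locally free groups and all finitely generated virtually free-by-cyclic groups with no subgroup $\F_k\rtimes\Z$, $2\le k<\infty$, among them the surface groups and the finitely generated Kleinian groups of infinite covolume. Along the way we answer Popa's question on the values of $1$-cocycles of free groups. We then construct a finitely generated non-amenable $\VC$-group whose $L^2$-Betti numbers are all zero. Its von Neumann algebra embeds into $L(\F_2)$, it is not treeable, and its Bernoulli action is not cocycle superrigid.
\end{abstract}

\maketitle

\section{Introduction}

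A \emph{cocycle action} of a countable group $\Gamma$ on a II$_1$ factor $N$ consists of automorphisms $\sigma_g$ and unitaries $v_{g,h}$ of $N$ with $\sigma_g\sigma_h=\Ad(v_{g,h})\sigma_{gh}$ and $v_{g,h}v_{gh,k}=\sigma_g(v_{h,k})v_{g,hk}$. It is \emph{free} when $\sigma_g$ is outer for $g\ne e$. Let $u_g$ be the canonical unitaries of the crossed product $N\rtimes\Gamma$. By a \emph{lifting} of a subgroup $G\subset\Gamma$ we mean a group morphism $\rho:G\to\U(N\rtimes\Gamma)$ with $\rho(g)\in\U(N)u_g$ for all $g\in G$. The cocycle $v$ vanishes exactly when $\Gamma$ itself has a lifting. As in [P18], we write $\VC$ for the class of groups for which this happens for every free cocycle action on every II$_1$ factor.

The main theorem of [P18] says that $\VC$ contains the countable amenable groups and is closed under countable free products amalgamated over a common finite subgroup. That paper also shows that $\VC$ lies in the class $\Wl$ of groups $\Gamma$ such that $L(\Gamma)$ embeds into $L(\F_2)$. In [P18, Remark 4.5.4$^\circ$] Popa suggests that these two classes may be equal, and perhaps equal to the class $\ME$ of treeable groups. He singles out as a test the groups $\F_{k_1}*_\Z\F_{k_2}*_\Z\cdots$, with $\Z$ maximal abelian in each factor, and he asks the following question. Given a free action of $\F_n$ on $N$ and a generator $g$ of a maximal abelian subgroup, is every unitary of $N$ the value at $g$ of a $1$-cocycle?

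There has been recent progress on the side of $\Wl$. Shlyakhtenko [Sh26a] proved that the commutator is freely complemented in $L(\F_2)$. He deduced that the factors of closed hyperbolic surface groups are free group factors, and that the factors of finitely generated non-elementary Fuchsian groups embed in interpolated free group factors. An isomorphism between the free group factors was announced in [OAI26]; see also [Sh26b]. These results do not deal with arbitrary cocycle actions. Vanishing cohomology has been extended to certain amenable locally compact groups [N26], but we know of no discrete $\VC$-groups in the literature other than those of [P18].

Our first result allows amalgamation over infinite subgroups. A finitely generated subgroup $H$ of a free group $F$ is \emph{compressed} if $\rk L\ge\rk H$ for every finitely generated $L$ with $H\subsetneq L\subset F$. It is \emph{strictly compressed} if this inequality is always strict. Maximal cyclic subgroups are strictly compressed.

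\begin{theorem}\label{A}
Let $H$ be a strictly compressed subgroup of a finitely generated free group $F$.

$1^\circ$ For any free cocycle action of $F$ on a $\mathrm{II}_1$ factor or on $L^\infty(X,\mu)$, every lifting of $H$ extends to a lifting of $F$.

$2^\circ$ If $\Gamma\in\VC$ contains a copy of $H$, then $\Gamma*_HF\in\VC$.
\end{theorem}

This answers Popa's question affirmatively, both for II$_1$ factors and for probability spaces, and it places all of his test groups in $\VC$. It also leads to much larger families. Below, a \emph{free-by-cyclic} group is a group $F\rtimes\Z$ with $F$ free of any rank.

\begin{theorem}\label{B}
The class $\VC$ contains:

$(a)$ all countable locally free groups;

$(b)$ all finitely generated virtually free-by-cyclic groups that have no subgroup of the form $\F_k\rtimes\Z$ with $2\le k<\infty$.
\end{theorem}

Part $(b)$ covers the finitely generated discrete subgroups of $PSL_2(\C)$ of infinite covolume, hence all surface groups. It also covers the one-relator groups with torsion or with negative immersions, and every treeable finitely generated virtually free-by-cyclic group (Corollary \ref{examples}). All of these groups therefore belong to $\Wl$.

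One might now expect $\VC$ to be the class of treeable groups. This is false, even for finitely generated groups.

\begin{theorem}\label{C}
There is a finitely generated group $\Lambda\in\VC$ which contains $\F_2$ and has $\beta^{(2)}_p(\Lambda)=0$ for all $p\ge0$. In particular $L(\Lambda)$ embeds into $L(\F_2)$ and $\Lambda$ is not treeable, so that
\[
\VC\not\subset\ME\qquad\text{and}\qquad\Wl\not\subset\ME .
\]
Moreover, the Bernoulli action $\Lambda\curvearrowright[0,1]^\Lambda$ has a $\mathbb T$-valued $1$-cocycle that is not cohomologous to a character.
\end{theorem}

Peterson and Sinclair [PS12] showed that $\mathbb T$-cocycle superrigidity of the Bernoulli action forces $\beta_1^{(2)}=0$. The last assertion of Theorem \ref{C} shows that the expected converse for non-amenable groups (see [Io18]) fails.

All three theorems rest on one estimate, proved in Section 2. To solve equations $\rho(w_i)=V_i$ for a lifting $\rho$ of a free group, we minimize a penalized distance. We test minimality by turning the generators, on the translates of a small projection, through angles given by a $1$-cocycle with values in the regular representation. Since a full turn has no effect, the defect at a minimizer turns out to be small in operator norm, and this yields convergence. Section 3 provides the cocycles needed for Theorem \ref{A}, using Jaikin-Zapirain's work [Ja24] and a dimension inequality for tempered representations. Section 4 reduces Theorem \ref{B}$(b)$ to Theorem \ref{A}, starting from a splitting theorem of Linton [L25a]. Section 5 constructs $\Lambda$.

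Two ideas are borrowed. Deforming free generators along an $\ell^2$-cocycle, and in particular using a small cocycle with a prescribed value on a long word (our Lemma \ref{long}), comes from [OAI26]. There the deformation is a flow inside a free group factor. The shape of $\Lambda$, a chain of virtually free groups with growing finite subgroups followed by one amalgamation, imitates Dunwoody's inaccessible group [Du93].

We do not obtain a full description of $\VC$. The inclusions $\ME\subset\VC$ and $\Wl\subset\VC$ remain open in general.

\section{Preliminaries and notations}

\begin{para}\label{lift}
{\bf Liftings.} From now on $(N,\tau)$ is either a II$_1$ factor or $L^\infty(X,\mu)$. In the second case, freeness of a cocycle action means that $\sigma$ comes from an essentially free probability measure preserving action. We put $\U_g=\U(N)u_g$. Thus $\U_g\U_h=\U_{gh}$, and each $\U_g$ is complete for both $\|\cdot\|_1$ and $\|\cdot\|_2$.

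A lifting $\rho$ of $G$ gives a genuine free action $g\mapsto\Ad\rho(g)$ of $G$ on $N$. A lifting of a free group is an arbitrary choice of elements of $\U_x$, for $x$ in a basis. Liftings of the factors of an amalgamated free product that agree on the common subgroup define a lifting of the product. A pointwise $\|\cdot\|_2$-limit of liftings is a lifting.
\end{para}

\begin{para}\label{finite}
{\bf Finite subgroups.} Let $\rho$ be a lifting of a finite subgroup $C\subset\Gamma$ and put $N^C=N\cap\rho(C)'$. This is again a II$_1$ factor or an abelian algebra. Any two liftings of $C$ are conjugate by a unitary of $N$. For factors see [J80] or [P18, 1.3], and in the abelian case use a fundamental domain. Hence $\U_g\cap\rho(C)'$ is non-empty whenever $g$ commutes with $C$.

Suppose a subgroup $P\subset\Gamma$ commutes with $C$ and $P\cap C=\{e\}$. Then the sets $\U_g\cap\rho(C)'$, $g\in P$, define a cocycle action of $P$ on $N^C$, whose liftings are the liftings of $P$ that commute with $\rho(C)$. This action is free. In the abelian case this is clear. In the factor case, an automorphism of $N$ that is trivial on $N^C$ is implemented by a unitary of the basic construction $N\rtimes C$, so it agrees modulo inner automorphisms with some $\sigma_c$, $c\in C$.
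\end{para}

\begin{lemma}\label{index}
If $\Gamma$ has a finite index subgroup $\Gamma_0\in\VC$, then $\Gamma\in\VC$.
\end{lemma}

\begin{proof}
Let $\Gamma$ act on the II$_1$ factor $N$. Take equivalent projections $p_y\in N$, $y\in\Gamma/\Gamma_0$, with sum $1$, and let $p$ be one of them. Each $\U_h$ contains unitaries commuting with $p$. Cutting them by $p$ gives a free cocycle action of $\Gamma_0$ on $pNp$, which has a lifting $\rho_0$. Choose representatives $r_y\in y$ and partial isometries $z_y\in Nu_{r_y}$ with $z_y^*z_y=p$ and $z_yz_y^*=p_y$. Then $\rho(g)=\sum_yz_{gy}\,\rho_0(r_{gy}^{-1}gr_y)\,z_y^*$ is a lifting of $\Gamma$.
\end{proof}

\begin{para}\label{jac}
{\bf Jacobians.} Let $F$ be free with basis $x_1,\dots,x_n$, and let $w_1,\dots,w_m\in F$. A \emph{cocycle} of $F$ will mean a map $b:F\to\ell^2_\R(F)$ with $b(gh)=b(g)+g\,b(h)$. The values $b(x_j)$ are arbitrary, and $b(w_i)=\sum_jJ_{ij}\,b(x_j)$, where $J\in M_{m\times n}(\Z[F])$ is the matrix of Fox derivatives. We view the \emph{Jacobian} $J$ also as an operator $\ell^2(F)^n\to\ell^2(F)^m$.

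Let $\mathcal D$ be the division closure of $\C[F]$ in the algebra of operators affiliated with $L(F)$. It is a division ring, by a theorem of Linnell. Suppose $w_1,\dots,w_m$ is a basis of a subgroup $H$. We use the following results of Jaikin-Zapirain [Ja24, Corollaries 1.2 and 1.4; see \S3.2 there for the passage from $\mathbb Q$ to $\C$].

\smallskip
(J1) If $H$ is compressed, then $J$ has rank $m$ over $\mathcal D$. In particular the operator $J$ has dense range.

(J2) If $H$ is strictly compressed, then any row in $\C[F]^n$ that is a left $\mathcal D$-linear combination of the rows of $J$ is a left $\C[F]$-linear combination of them.
\end{para}

\begin{para}\label{tools}
{\bf Two classical tools.} Ekeland's principle [E74] applies to a bounded continuous function $E$ on a complete metric space and to any $\delta,\eta>0$. It gives a point $x$ with $E(x)\le\inf E+\delta$ and $E(x')\ge E(x)-\eta\,d(x,x')$ for all $x'$.

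Connes' theorem [C74, Theorem 1.2.1] applies to a properly outer automorphism $\theta$ and to any $\delta>0$. It says that every non-zero projection majorizes a non-zero projection $q$ with $\|q\theta(q)\|\le\delta$.
\end{para}

\section{A variational estimate for word equations}

Given an action $\alpha$ of a group $G$ on $N$, and elements $f\in\R[G]$ and $q\in N$, we write $f\cdot q=\sum_gf(g)\alpha_g(q)$. If $q$ is a projection and $\theta\in\R$, then
\[
\|e^{\ii\theta f\cdot q}-1\|_1\le|\theta|\,\|f\|_1\,\tau(q).
\]
This bound is the reason we apply Ekeland's principle with the $L^1$-metric.

\begin{lemma}\label{key}
Let $\alpha$ be a free trace preserving action of $G$ on $N$. For $1\le j\le p$, let $D_j\in\U(N)$, let $\kappa_j>0$, and let $f_j=f_{j,1}+\dots+f_{j,l_j}$ with all $f_{j,k}\in\R[G]$. Assume $f_1(e)=1$. Put
\[
D_j(\theta,q)=e^{\ii\theta f_{j,1}\cdot q}\cdots e^{\ii\theta f_{j,l_j}\cdot q}\,D_j .
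\]
Suppose that for some $\varepsilon>0$, all $\theta\in\R$ and all projections $q\in N$,
\begin{equation}\label{min}
\sum_j\kappa_j\big(\|D_j(\theta,q)-1\|_2^2-\|D_j-1\|_2^2\big)\ge-\varepsilon|\theta|\,\tau(q).
\end{equation}
Then, in operator norm,
\[
\kappa_1\|D_1-1\|\le2\pi^2B+2\pi\varepsilon,\qquad\text{where }B=\sum_j\kappa_j\|f_j\|_2^2-\kappa_1 .
\]
\end{lemma}

\begin{proof}
Let $\Omega\subset G$ be a finite set containing the supports of all $f_{j,k}$, and write $q_g=\alpha_g(q)$. Call a projection $q$ \emph{$\delta$-thin} if $\|q_gq_h\|\le\delta$ for all distinct $g,h\in\Omega$. By repeated use of Connes' theorem, every non-zero projection majorizes a non-zero $\delta$-thin one.

Fix $\theta$, let $q$ be $\delta$-thin, and expand the exponentials in power series. A monomial $q_{g_1}\cdots q_{g_r}$ in which the $g_i$ are not all equal has $L^1$-norm at most $\delta\tau(q)$. The other monomials add up to $1+\sum_g(e^{\ii\theta f_j(g)}-1)q_g$. Since $\|u-1\|_2^2=2-2\Re\tau(u)$ for a unitary $u$, the left side of \eqref{min} equals $2\tau(qZ(\theta))+O(\delta\tau(q))$. Here the implied constant does not depend on $q$ or $\delta$, and
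\[
Z(\theta)=\sum_{j,g}\kappa_j\Re\big[(1-e^{\ii\theta f_j(g)})\,\alpha_g^{-1}(D_j)\big]\in N .
\]
Taking $q$ under the spectral projections of $Z(\theta)$, with $\delta$ small, we get $Z(\theta)\ge-\varepsilon|\theta|/2$.

As $Z(0)=0$, letting $\theta\to0^\pm$ gives $\|Z'(0)\|\le\varepsilon/2$. Therefore
\[
\sum_{j,g}\kappa_j\Re\big[(1-e^{\ii\theta f_j(g)}+\ii\theta f_j(g))\,\alpha_g^{-1}(D_j)\big]=Z(\theta)-\theta Z'(0)\ge-\varepsilon|\theta| .
\]
We keep the term $(j,g)=(1,e)$ and bound the others using $|1-e^{\ii s}+\ii s|\le s^2/2$. This gives
\[
\kappa_1\Re\big[(1-e^{\ii\theta}+\ii\theta)D_1\big]\ge-\theta^2B/2-\varepsilon|\theta|\qquad\text{for all }\theta\in\R .
\]
Let $e^{\ii\psi}$ lie in the spectrum of $D_1$, with $|\psi|\le\pi$. Take $\theta=2\pi-\psi$ if $\psi\ge0$, and $\theta=-2\pi-\psi$ otherwise. Then $\pi\le|\theta|\le2\pi$ and
\[
\Re\big[(1-e^{\ii\theta}+\ii\theta)e^{\ii\psi}\big]=-(1-\cos\psi)-|\theta|\,|\sin\psi|\le-|1-e^{\ii\psi}| .
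\]
Hence $\kappa_1|1-e^{\ii\psi}|\le2\pi^2B+2\pi\varepsilon$.
\end{proof}

With $F$, $x_j$ and $w_i$ as in \ref{jac}, and for $\kappa>0$, we define
\[
\gamma(\kappa)=\max_{1\le i\le m}\ \inf_b\Big\{\sum_j\|b(x_j)\|_2^2+\kappa\,\|b(w_i)-\delta_e\|_2^2+\kappa\sum_{k\ne i}\|b(w_k)\|_2^2\Big\},
\]
where $b$ runs over the cocycles of $F$. This function is positive and non-decreasing, and it depends only on the words $w_i$.

\begin{proposition}\label{est}
Consider a free cocycle action of $F$ on $N$, and let $V_i\in\U_{w_i}$. For liftings $\rho,\rho_0$ of $F$, put
\[
d(\rho,\rho_0)^2=\sum_j\|\rho(x_j)-\rho_0(x_j)\|_2^2,\qquad\Delta(\rho)^2=\sum_i\|\rho(w_i)-V_i\|_2^2 .
\]
Then for every $\rho_0$ and every $\kappa>0$,
\[
\inf_\rho\big\{d(\rho,\rho_0)^2+\kappa\Delta(\rho)^2\big\}\le1000\sqrt m\;\gamma(\kappa)\,\Delta(\rho_0).
\]
\end{proposition}

\begin{proof}
Write $E_\kappa(\rho)$ for the expression in braces and $\mu(\kappa)$ for its infimum. We first show that for each $\delta>0$ there is a lifting $\rho$ with
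\begin{equation}\label{apriori}
E_\kappa(\rho)\le\mu(\kappa)+\delta\qquad\text{and}\qquad\|\rho(w_i)-V_i\|\le200\,\gamma(\kappa)/\kappa\quad\text{for all }i .
\end{equation}
This is trivial if $\gamma(\kappa)\ge\kappa/100$, so assume otherwise. For each $i$, pick a cocycle $b_i$ with values in $\R[F]$ at which the expression defining $\gamma(\kappa)$ is less than $2\gamma(\kappa)$. The coefficient of $e$ in $b_i(w_i)$ then exceeds $1/2$. Dividing $b_i$ by this coefficient, we arrange that $b_i(w_i)(e)=1$ and
\[
\sum_j\|b_i(x_j)\|_2^2+\kappa\sum_k\|b_i(w_k)\|_2^2-\kappa\le8\gamma(\kappa).
\]
Let $\rho$ be given by Ekeland's principle for $E_\kappa$, with the metric $\sum_j\|\rho(x_j)-\rho'(x_j)\|_1$ and with constants $\delta$ and $\eta$. Put $\alpha_g=\Ad\rho(g)$.

Fix $i$ and let $b=b_i$. Given $\theta$ and $q$, define a lifting $\rho'$ by $\rho'(x_j)=e^{\ii\theta b(x_j)\cdot q}\rho(x_j)$. The same formula then holds with $x_j^{-1}$ in place of $x_j$. So for a word $w=s_1\cdots s_l$ in the letters $x_j^{\pm1}$,
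\[
\rho'(w)=e^{\ii\theta h_1\cdot q}\cdots e^{\ii\theta h_l\cdot q}\rho(w),\qquad h_k=s_1\cdots s_{k-1}b(s_k),\qquad h_1+\dots+h_l=b(w).
\]
Ekeland's inequality for $\rho'$ is thus an instance of \eqref{min}, with $\varepsilon=\eta\sum_j\|b(x_j)\|_1$. The unitaries involved are $\rho(w_k)V_k^*$, with weight $\kappa$ and with $k=i$ listed first, and $\rho(x_j)\rho_0(x_j)^*$, with weight $1$. By Lemma \ref{key},
\[
\kappa\|\rho(w_i)-V_i\|\le16\pi^2\gamma(\kappa)+2\pi\varepsilon .
\]
If $\eta$ was chosen small enough, this proves \eqref{apriori}.

Now fix $\kappa$ and put $a=200\sqrt m\,\gamma(\kappa)$ and $\Delta_0=\Delta(\rho_0)$. We may assume $\Delta_0>0$. For $\kappa'\le\kappa$, evaluating $E_{2\kappa'}$ at the liftings given by \eqref{apriori} for $\kappa'$ shows that
\[
\mu(2\kappa')\le\mu(\kappa')+a^2/\kappa' .
\]
Also $\mu(\kappa')\le E_{\kappa'}(\rho_0)=\kappa'\Delta_0^2$. Let $r\ge0$ be the least integer with $2^{-r}\kappa\le a/\Delta_0$. Then
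\[
\mu(\kappa)\le2^{-r}\kappa\,\Delta_0^2+\sum_{j=1}^r\frac{2^ja^2}{\kappa}\le a\Delta_0+4a\Delta_0 .\qedhere
\]
\end{proof}

\begin{corollary}\label{solve}
Keep the notation of Proposition \ref{est}.

$1^\circ$ If $J$ has dense range, then $\inf_\rho\Delta(\rho)=0$.

$2^\circ$ If $J$ is surjective, there is a lifting $\rho$ of $F$ with $\rho(w_i)=V_i$ for all $i$.
\end{corollary}

\begin{proof}
In case $1^\circ$ we have $\gamma(\kappa)/\kappa\to0$ as $\kappa\to\infty$, and Proposition \ref{est} applies.

In case $2^\circ$ the function $\gamma$ is bounded. Put $c=2000\sqrt m\,\sup\gamma$. Given a lifting $\rho_k$, Proposition \ref{est} with $\kappa$ large yields $\rho_{k+1}$ such that
\[
d(\rho_{k+1},\rho_k)^2\le c\,\Delta(\rho_k)\qquad\text{and}\qquad\Delta(\rho_{k+1})\le\Delta(\rho_k)/4 .
\]
The sequence $(\rho_k)$ is Cauchy, and its limit $\rho$ has $\Delta(\rho)=0$.
\end{proof}

We need one more consequence of Lemma \ref{key} in Section 5.

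\begin{corollary}\label{dihedral}
Consider a free cocycle action of $\Gamma$ on $N$. Let $c_1,c_2\in\Gamma$ be involutions whose product has infinite order. Let $s_k\in\U_{c_k}$ satisfy $s_k^2=1$, and put $N_k=N\cap\{s_k\}'$. Then $\U(N_1)\,\U(N_2)$ is dense in $\U(N)$.
\end{corollary}

\begin{proof}
Let $G=\langle c_1,c_2\rangle\simeq\Z/2*\Z/2$. A vector of $\ell^2(G)$ orthogonal to the fixed spaces of both $c_1$ and $c_2$ is fixed by $c_1c_2$, so it is zero. Hence, given $\delta>0$, there are $h_k=c_kh_k\in\R[G]$ such that $f=h_1+h_2$ satisfies $f(e)=1$ and $\|f\|_2^2-1<\delta$.

Given $V\in\U(N)$, apply Ekeland's principle to $\|z_1z_2V^*-1\|_2^2$ on $\U(N_1)\times\U(N_2)$, with the $L^1$-metric. At the resulting point $(z_1,z_2)$, let $G$ act on $N$ by $\Ad s_1$ and $\Ad(z_1s_2z_1^*)$. Then
\[
z_1'=e^{\ii\theta h_1\cdot q}z_1\in\U(N_1),\qquad z_2'=z_1^*e^{\ii\theta h_2\cdot q}z_1z_2\in\U(N_2),
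\]
and $z_1'z_2'=e^{\ii\theta h_1\cdot q}e^{\ii\theta h_2\cdot q}z_1z_2$. Lemma \ref{key} with $p=1$ gives $\|z_1z_2-V\|\le2\pi^2\delta+2\pi\varepsilon$, where $\varepsilon$ is as small as we like.
\end{proof}

\section{Extension of liftings inside free groups}

To deduce Theorem \ref{A} from Corollary \ref{solve}, we have to upgrade dense range to surjectivity. We do so with the following inequality. Its proof uses a trace identity like the one in Foster's theorem on electrical networks.

\begin{lemma}\label{dim}
Let $F$ be free on $x_1,\dots,x_n$, and let $\pi$ be a unitary representation of $F$ weakly contained in the regular representation. Then every finite dimensional subspace $V$ of the space of $\pi$ satisfies
\[
\sum_{j=1}^n\dim\big(V\cap\pi(x_j)V\big)\le\dim V .
\]
\end{lemma}

\begin{proof}
Let $S=\{x_j^{\pm1}\}$. For $s\in S$ put $V_s=V\cap\pi(s)V$, so that $\pi(s)V_{s^{-1}}=V_s$. Let $P$ and $P_s$ be the orthogonal projections onto $V$ and $V_s$. A \emph{section} on a set $T\subset F$ is a map $\xi:T\to V$ such that
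\[
P_s\xi(g)=\pi(s)P_{s^{-1}}\xi(gs)\qquad\text{whenever }s\in S\text{ and }g,gs\in T .
\]
For any vector $\zeta$, the map $g\mapsto P\pi(g)^{-1}\zeta$ is a section on $F$. Haagerup's inequality [H79] gives $\sum_{|g|=k}|\langle\pi(g)y,\zeta\rangle|^2\le(k+1)^2\|y\|^2\|\zeta\|^2$. So for a fixed $0<t<1$, these sections have finite \emph{energy} $\sum_gt^{|g|}\|\xi(g)\|^2$.

Let $T_s$ be the set of elements whose reduced form does not begin with $s$. For $y\in V_s$, consider the least energy of a section on $T_s$ with $P_s\xi(e)=y$. It is finite, as one sees by taking $\zeta=y$, and it is at least $\|y\|^2$. It is the square of a quotient norm of a Hilbert space, so it equals $\langle Q_sy,y\rangle$ for a positive invertible operator $Q_s$ on $V_s$. Put $Q_s'=\pi(s)Q_{s^{-1}}\pi(s)^{-1}$, which also acts on $V_s$.

The set $T_s$ is the disjoint union of $\{e\}$ and the branches $rT_{r^{-1}}$, for $r\in S\setminus\{s\}$. Minimizing on each branch separately, we get
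\[
\langle Q_sy,y\rangle=\min\Big\{\|z\|^2+t\sum_{r\ne s}\langle Q_r'P_rz,P_rz\rangle\ :\ z\in V,\ P_sz=y\Big\}.
\]
Thus the operator $R=1+t\sum_{r\in S}P_rQ_r'P_r$ on $V$ satisfies
\[
\min\{\langle Rz,z\rangle:P_sz=y\}=\langle(Q_s+tQ_s')y,y\rangle .
\]
The left side is also equal to $\langle(P_sR^{-1}P_s)^{-1}y,y\rangle$. Hence $P_sR^{-1}P_s=(Q_s+tQ_s')^{-1}\ge(Q_s+Q_s')^{-1}$ on $V_s$, and
\[
\dim V=\Tr(R^{-1}R)\ge t\sum_{s\in S}\Tr\big((Q_s+Q_s')^{-1}Q_s'\big).
\]
After conjugation by $\pi(s)$, the term indexed by $s^{-1}$ becomes $\Tr((Q_s+Q_s')^{-1}Q_s)$. So the terms indexed by $s$ and $s^{-1}$ add up to $\dim V_s$. Now let $t\to1$.
\end{proof}

\begin{proposition}\label{gap}
If $w_1,\dots,w_m$ is a basis of a strictly compressed subgroup of $F$, then the Jacobian $J$ is surjective.
\end{proposition}

\begin{proof}
Suppose not. Then $JJ^*$ is not invertible in $M_m(C^*_r(F))$, so some state vanishes on it. The GNS construction gives a representation $\pi$ of $C^*_r(F)$ and vectors $v_1,\dots,v_m$, not all zero, with $\sum_i\pi(J_{ij})^*v_i=0$ for all $j$. Make the space of $\pi$ a right $\C[F]$-module by setting $vg=\pi(g)^{-1}v$. Since $J$ has real coefficients, $\sum_iv_iJ_{ij}=0$.

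Let $\ell=\max_i|w_i|$ and let $V$ be the span of the vectors $v_ig$ with $|g|\le\ell$. Let $\mathcal M$ be the quotient of the free right module $V\otimes\C[F]$ by the submodule $\mathcal R'$ generated by the elements
\[
y\otimes x_j-yx_j\otimes1,\qquad y\in V\cap\pi(x_j)V,\quad1\le j\le n .
\]
By Lemma \ref{dim}, $\mathcal R'$ is generated by at most $\dim V$ elements. Induction on $|g|$ shows that $v_i\otimes g=v_ig\otimes1$ in $\mathcal M$ when $|g|\le\ell$. Hence the map $\C[F]^m\to\mathcal M$ given by $(a_i)\mapsto\sum_iv_i\otimes a_i$ is onto, and its kernel $\mathcal R$ contains the columns of $J$. Moreover $\mathcal R\ne\C[F]^m$, because $y\otimes a\mapsto ya$ is well defined and non-zero on $\mathcal M$.

Submodules of free $\C[F]$-modules are free and have a well defined rank [Co64]. Schanuel's lemma gives $\mathcal R\oplus\C[F]^{\dim V}\simeq\mathcal R'\oplus\C[F]^m$. So $\mathcal R$ is free of some rank $k\le m$. Let $A$ be an $m\times k$ matrix whose columns form a basis of $\mathcal R$. Then $J=AJ'$ for a $k\times n$ matrix $J'$ over $\C[F]$.

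By (J1), $k=m$ and $A$ is invertible over $\mathcal D$. By (J2), $J'=A'J$ for a matrix $A'$ over $\C[F]$. Thus $AA'J=J$, and (J1) forces $AA'=1$. This says that $\mathcal R=\C[F]^m$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Part $1^\circ$ follows from Proposition \ref{gap} and Corollary \ref{solve}.$2^\circ$. For $2^\circ$, choose a lifting of $\Gamma$ and extend its restriction to $H$ to a lifting of $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}$(a)$]
Let $\Gamma=\{g_1,g_2,\dots\}$ be locally free and put $F_0=\{e\}$. Among the finitely generated subgroups containing $F_{k-1}$ and $g_k$, let $F_k$ be one of least rank. Then $F_k$ is compressed in $F_{k+1}$.

By (J1) and Corollary \ref{solve}.$1^\circ$, any lifting $\rho_k$ of $F_k$ is a pointwise limit of restrictions of liftings of $F_{k+1}$. So we can choose recursively liftings $\rho_k$ of $F_k$ with $\|\rho_{k+1}(g_i)-\rho_k(g_i)\|_2<2^{-k}$ for $i\le k$. They converge pointwise to a lifting of $\Gamma$.
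\end{proof}

\begin{remarks}
$1^\circ$ Let $\sigma$ be a genuine free action of $\F_n$, let $\langle g\rangle$ be maximal abelian, and let $u\in\U(N)$. Theorem \ref{A} gives a lifting $\rho$ with $\rho(g)=uu_g$. Then $h\mapsto\rho(h)u_h^*$ is a $1$-cocycle with value $u$ at $g$, as Popa's question asks. For $n=\infty$, work in a finitely generated free factor that contains $g$. Extending one lifting of $\Z$ to each factor shows that all the groups $\F_{k_1}*_\Z\F_{k_2}*_\Z\cdots$ of the introduction are in $\VC$.

$2^\circ$ For a non-trivial cyclic subgroup $H$, the hypothesis of Theorem \ref{A} is necessary. Indeed, if liftings of $H$ always extend to $F$, then $F*_HF*_HF\in\VC$. When $H$ is not maximal cyclic, its centralizer in this group is non-amenable, which [P18, Theorem 0.2] forbids.
\end{remarks}

\section{Virtually free-by-cyclic groups with the property $\VC$}

We deduce Theorem \ref{B}$(b)$ from a structure result.

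\begin{proposition}\label{structure}
Let $\Gamma=F\rtimes_\varphi\langle t\rangle$ be finitely generated, with $F$ a non-trivial free group. Assume $\Gamma$ has no subgroup $\F_k\rtimes\Z$ with $2\le k<\infty$. Then for some $n\ge1$,
\[
F\rtimes\langle t^n\rangle=\Gamma'*_HE ,
\]
where $E$ is a finitely generated free group, $H$ is strictly compressed in $E$, and $\Gamma'$ is a free product of countably many amenable groups.
\end{proposition}

We recall some terminology; see [BFH00, \S2.6]. A \emph{free factor system} of a free group $G$ is the family $\mathcal A$ of all conjugates of non-trivial finitely generated subgroups $G_1,\dots,G_p$ such that $G_1*\dots*G_p$ is a free factor of $G$. Its \emph{complexity} is $c(\mathcal A)=\sum_i(2\rk G_i-1)$. We write $\mathcal A\prec\mathcal B$ if each member of $\mathcal A$ lies in a member of $\mathcal B$. The following facts are standard consequences of the Kurosh subgroup theorem.

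\smallskip
(K1) Distinct members of $\mathcal A$ intersect trivially, and each member is its own normalizer.

(K2) Any subgroup $L\subset G$ is the free product of a free group and of representatives for the $L$-conjugacy classes of the non-trivial groups $L\cap K$, $K\in\mathcal A$. If $L$ is finitely generated, these groups form a free factor system of $L$. The non-trivial intersections of members of two systems form a system.

(K3) If $\mathcal A\prec\mathcal B$, then $c(\mathcal A)\le c(\mathcal B)$, with equality only if $\mathcal A=\mathcal B$.

\begin{proof}[Proof of Proposition \ref{structure}]
We split the proof into five steps.

\smallskip
\emph{Step 1: a splitting.} By Linton's theorem [L25a, Theorem 1.1], $F=B*(*_{i\in\Z}C_i)$, where $B$ and $C_0$ are finitely generated and $C_i=\varphi^i(C_0)$. Choose $m$ so that $A_0=B*C_{-m}*\dots*C_m$ contains $\varphi(B)$. Put $r=\rk A_0$, $A_i=\varphi^i(A_0)$ and $E_{i,j}=\langle A_i,\dots,A_j\rangle$.

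By induction, $E_{0,j}=A_0*C_{m+1}*\dots*C_{m+j}$. Applying $\varphi^i$, we get $E_{i,j}=A_i*C_{m+i+1}*\dots*C_{m+j}$. So each $E_{i,j}$ is a free factor of $F$, and
\[
E_{i,k}=E_{i,j}*_{A_j}E_{j,k}\qquad\text{for }i\le j\le k .
\]
These groups exhaust $F$. Hence for each $n\ge1$, the group $F\rtimes\langle t^n\rangle$ is the HNN extension of $E_{0,n}$ whose stable letter $t^n$ conjugates $A_0$ onto $A_n$.

\smallskip
\emph{Step 2: an invariant system.} Let $\mathcal A_l$ be the free factor system of $F$ formed by the non-trivial groups $\bigcap_{i=0}^lg_iA_ig_i^{-1}$, with $g_i\in F$. We have $\mathcal A_{l+1}\prec\mathcal A_l$ and $\mathcal A_{l+1}\prec\varphi(\mathcal A_l)$. Fix $l\ge1$ with $c(\mathcal A_{l+1})=c(\mathcal A_l)$ and put $\mathcal K=\mathcal A_l$. By (K3), $\varphi(\mathcal K)=\mathcal K$, so $\mathcal K$ is invariant under conjugation by $\Gamma$.

Since $\mathcal K$ consists of finitely many $F$-conjugacy classes, each $K\in\mathcal K$ is normalized by an element outside $F$. So $\Gamma$ contains a group $K\rtimes\Z$, and our hypothesis forces $K$ to be cyclic. By (K1), the normalizer $N_\Gamma(K)$ meets $F$ in $K$. It is therefore amenable.

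\smallskip
\emph{Step 3: the subgroup $H$.} Put $n=4rl$ and $E=E_{0,n}$. Consider the finitely generated subgroups of $E$ that contain $A_0\cup A_n$ and have the least possible rank. Ascending chains of subgroups of bounded rank in a free group terminate [T51], so there is a maximal such subgroup $H$. It is strictly compressed in $E$, and $\rk H\le2r$.

Let $\Gamma'$ be the HNN extension of $H$ whose stable letter $t^n$ conjugates $A_0$ onto $A_n$. Comparing presentations gives $F\rtimes\langle t^n\rangle=\Gamma'*_HE$.

\smallskip
\emph{Step 4: a splitting of $\Gamma'$ over cyclic groups.} For $0\le j\le n$, let $\mathcal B_j$ be the free factor system of $H$ formed by the non-trivial groups $H\cap gE_{j,n}g^{-1}$, $g\in E$. Then $\mathcal B_{j+1}\prec\mathcal B_j$ and $0\le c(\mathcal B_j)\le4r-1$. So $\mathcal B_j=\mathcal B_{j+l}$ for some $j\le n-l$. Fix this $j$.

Let $L=H\cap gA_jg^{-1}$ be non-trivial, with $g\in E$. It lies in a member of $\mathcal B_j=\mathcal B_{j+l}$, so it is conjugate into $E_{j+l,n}$. Thus for $j\le i\le j+l$, the group $L$ is conjugate into both factors of $E=E_{0,i}*_{A_i}E_{i,n}$. It then fixes an edge of the Bass--Serre tree, so it is conjugate into $A_i$. Consequently $L$ lies in a member of $\varphi^j(\mathcal A_l)=\mathcal K$.

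The action of $H$ on the Bass--Serre tree of $E_{0,j}*_{A_j}E_{j,n}$ presents $H$ as a graph of groups with edge groups $H\cap gA_jg^{-1}$. The groups $H\cap E_{0,j}\supset A_0$ and $H\cap E_{j,n}\supset A_n$ sit at two distinct vertices. We obtain $\Gamma'$ by joining these two vertices with one more edge. Collapse that edge. The new vertex group is generated by $H\cap E_{0,j}$ and $t^{-n}(H\cap E_{j,n})t^n$, so it lies in $F$.

Hence $\Gamma'$ acts without inversions on a countable tree $T$, with vertex stabilizers contained in $F$, and with each non-trivial edge stabilizer contained in a member of $\mathcal K$.

\smallskip
\emph{Step 5: $\Gamma'$ is a free product.} We use a variant of the tree of cylinders [GL11]. For $K\in\mathcal K$, let $T_K\subset T$ be the set of points fixed by some non-trivial element of $K\cap\Gamma'$. As $K$ is cyclic, $T_K$ is empty or a subtree. By (K1), each edge with non-trivial stabilizer lies in exactly one $T_K$.

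For each non-empty $T_K$, delete its edges and join all its vertices to a new vertex $v_K$. The result is again a tree on which $\Gamma'$ acts. The stabilizer of $v_K$ lies in $N_\Gamma(K)$, so it is amenable.

Let $v$ be an old vertex, with stabilizer $G_v\subset F$. The edges at $v$ with non-trivial stabilizer are the edges $(v,v_K)$ with $G_v\cap K\ne\{e\}$, and the stabilizer of such an edge is $G_v\cap K$. Their $G_v$-orbits correspond to the $G_v$-conjugacy classes of these intersections. So by (K2), each old vertex group of the quotient graph of groups is the free product of its incident edge groups and a free group. Every edge with non-trivial group joins an old vertex to a new one. It follows that $\Gamma'$ is the free product of the new vertex groups and a free group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}$(b)$]
By Lemma \ref{index} we may assume that the group is $F\rtimes\Z$, and we may assume $F$ is non-trivial. In Proposition \ref{structure} we have $\Gamma'\in\VC$, by [P18, Theorem 0.1]. Theorem \ref{A} gives $\Gamma'*_HE\in\VC$, and Lemma \ref{index} finishes the proof.
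\end{proof}

\begin{corollary}\label{examples}
The following groups belong to $\VC$, and hence to $\Wl$:

$(a)$ finitely generated discrete subgroups of $PSL_2(\C)$ of infinite covolume, in particular all finitely generated Fuchsian groups;

$(b)$ one-relator groups with torsion or with negative immersions;

$(c)$ cubulated locally quasi-convex hyperbolic groups;

$(d)$ finitely generated treeable groups that are virtually free-by-cyclic, or virtually RFRS of virtual cohomological dimension $2$.
\end{corollary}

\begin{proof}
$(a)$ We may assume the group is non-elementary and, by Selberg's lemma, torsion free. It is then the fundamental group of an open aspherical $3$-manifold, so it is virtually free-by-cyclic [KL23b, Theorem 1.1]. Its finitely generated non-elementary subgroups have infinite covolume, hence negative Euler characteristic. But $\F_k\rtimes\Z$ has Euler characteristic $0$.

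$(b)$ and $(c)$. These groups are virtually free-by-cyclic, by [KL23a] and by Linton's appendix to [FLS26] respectively. The groups in $(b)$ are also locally quasi-convex hyperbolic [L25b, Theorem 1.4]. An infinite quasi-convex normal subgroup of a hyperbolic group has finite index, which excludes $\F_k\rtimes\Z$.

$(d)$ Treeability passes to subgroups [G00]. A treeable group has $\beta_2^{(2)}=0$, and it has $\beta_1^{(2)}>0$ unless it is amenable [G02]. The latter fact excludes $\F_k\rtimes\Z$ for $2\le k<\infty$. Finally, a finitely generated RFRS group of dimension $2$ with $\beta_2^{(2)}=0$ is virtually free-by-cyclic [F24].
\end{proof}

\section{A non-treeable group with the property $\VC$}

We will build a chain of virtually free groups $G_n$ with $\beta_1^{(2)}(G_n)\to0$, such that liftings of $G_n$ extend \emph{approximately} to $G_{n+1}$. This is possible because a small change of the generators can move a long word anywhere. Call a word in a free group \emph{even} if its exponent sum in each generator is even.

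\begin{lemma}\label{long}
Given $L\ge1$ and $\varepsilon>0$, there are even words $w_1,\dots,w_L\in\F_3$ with the following property. For any free cocycle action of $\F_3$, any lifting $\rho_0$ and any $V_i\in\U_{w_i}$, there is a lifting $\rho$ such that $\|\rho(w_i)-V_i\|_2<\varepsilon$ for all $i$, and $\|\rho(x)-\rho_0(x)\|_2<\varepsilon$ for each of the three generators $x$.
\end{lemma}

\begin{proof}
First let $L=1$. The choice of cocycle here follows the idea of [OAI26, Lemma 4.1]. Write $\F_3=\langle x,y,z\rangle$ and put $g_k=y^kzy^{-k}$ and $p_k=xg_1\,xg_2\cdots xg_k$. The elements $x,g_1,g_2,\dots$ are free, and hence so are $p_1,p_2,\dots$. Take $w_1=p_n$ with $n$ even.

The cocycle with $b(x)=\xi$ and $b(y)=b(z)=0$ has $b(w_1)=T\xi$, where $T=1+p_1+\dots+p_{n-1}$. So, for this word,
\[
\gamma(1)\le\inf_\xi\big(\|\xi\|_2^2+\|T\xi-\delta_e\|_2^2\big)=\tau\big((1+TT^*)^{-1}\big).
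\]
By the free central limit theorem [VDN92], $TT^*/n$ converges in distribution to the free Poisson law of parameter $1$, which has no atom at $0$. Hence $\gamma(1)\to0$ as $n\to\infty$. Since $\Delta(\rho_0)\le2$, Proposition \ref{est} with $\kappa=1$ gives the claim for large $n$.

For general $L$, choose $w_1,\dots,w_{L-1}$ for the tolerance $\varepsilon/2$, and let $\ell\ge1$ bound their lengths. Then choose $w_L$ for the tolerance $\varepsilon/(2\ell)$. Adjust the first $L-1$ words, and then the last. The second adjustment moves each earlier word by less than $\varepsilon/2$.
\end{proof}

Let $c\in S_3$ be a transposition and let $k\in S_3$ be a $3$-cycle. Put
\[
P=\langle S_3,x_1,\dots,x_6\mid cx_j=x_jc,\ 1\le j\le6\rangle .
\]
Then $P=P^0\rtimes S_3$, where $P^0=\F_6*\F_6*\F_6$, and $S_3$ permutes the three copies of $\F_6$ as it permutes $S_3/\langle c\rangle$.

\begin{proposition}\label{fold}
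For each $\varepsilon>0$ there are $t_1,\dots,t_6\in P^0$ such that:

$1^\circ$ They freely generate a free group, and together with $S_3$ they generate $P$.

$2^\circ$ For any free cocycle action of $P$, any lifting $\rho$ of $S_3$ and any $V_j\in\U_{t_j}$, one can extend $\rho$ to a lifting of $P$ with $\|\rho(t_j)-V_j\|_2<\varepsilon$ for all $j$.
\end{proposition}

\begin{proof}
Let $v_1,v_2,v_3$ be the words given by Lemma \ref{long} for the tolerance $\varepsilon/2$, and let $\ell\ge1$ bound their lengths. Choose $\delta>0$ with $(5\ell+1)\delta<\varepsilon/2$. Let $w_1,\dots,w_6\in\langle x_4,x_5,x_6\rangle$ be the words given by Lemma \ref{long} for the tolerance $\delta$. Put $y=kx_4^2k^{-1}$, and for $j=1,2,3$ define
\[
t_j=w_{2j-1}\,y\,w_{2j}\,x_j,\qquad t_{3+j}=v_j(t_1,t_2,t_3)\,x_{3+j}.
\]

$1^\circ$ The group generated by $S_3$ and the $t_j$ contains $x_4,x_5,x_6$, and then also $x_1,x_2,x_3$. Consider the morphism $P\to(\Z/2)^6$ that kills $S_3$ and sends the $x_j$ to the standard basis. As our words are even, it sends the $t_j$ to the same basis. So the subgroup $\langle t_1,\dots,t_6\rangle$ of the free group $P^0$ has rank $6$, and the $t_j$ form a basis of it.

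$2^\circ$ Put $s=\rho(c)$. Extensions of $\rho$ to $P$ correspond to $6$-tuples $X_j\in\U_{x_j}\cap\{s\}'$. By \ref{finite} such tuples exist, and we fix one. We proceed in three steps.

First, apply Lemma \ref{long} to $\langle t_1,t_2,t_3\rangle\simeq\F_3$, starting from the lifting $t_j\mapsto V_j$. This gives $V_j'\in\U_{t_j}$, for $j=1,2,3$, with
\begin{equation}\label{first}
\|V_j'-V_j\|_2<\varepsilon/2,\qquad\|v_j(V_1',V_2',V_3')X_{3+j}-V_{3+j}\|_2<\varepsilon/2 .
\end{equation}

Second, put $Y=\rho(k)X_4^2\rho(k)^*\in\U_y$. The elements $cyc$ and $y$ lie in different free factors of $P^0$, so $c\cdot ycy^{-1}$ has infinite order. Let $N_1=N\cap\{s\}'$. Corollary \ref{dihedral}, applied to $s$ and $YsY^*$, shows that $\U(N_1)\,Y\,\U(N_1)$ is dense in $\U_y$. Each set $\U_{w_i}\cap\{s\}'$ is both a left and a right coset of $\U(N_1)$. So we can choose $W_i\in\U_{w_i}\cap\{s\}'$, $1\le i\le6$, with
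\[
\|W_{2j-1}YW_{2j}X_j-V_j'\|_2<\delta,\qquad j=1,2,3 .
\]

Third, apply Lemma \ref{long} to the free cocycle action of $\langle x_4,x_5,x_6\rangle$ on $N_1$ described in \ref{finite}. This gives $X_j'\in\U_{x_j}\cap\{s\}'$, for $j=4,5,6$, with
\[
\|X_j'-X_j\|_2<\delta,\qquad\|w_i(X_4',X_5',X_6')-W_i\|_2<\delta .
\]

Extend $\rho$ to $P$ using the tuple $(X_1,X_2,X_3,X_4',X_5',X_6')$. Then $\|\rho(y)-Y\|_2<2\delta$, so $\|\rho(t_j)-V_j'\|_2<5\delta$ for $j\le3$. With \eqref{first}, this gives
\[
\|\rho(t_j)-V_j\|_2<5\delta+\varepsilon/2<\varepsilon,\qquad\|\rho(t_{3+j})-V_{3+j}\|_2<5\ell\delta+\delta+\varepsilon/2<\varepsilon .\qedhere
\]
\end{proof}

\begin{para}\label{construction}
{\bf The construction.} Let $K_1,K_2,\dots$ be copies of $S_3$, with transpositions $c_n\in K_n$. For $n\ge0$, put
\[
Q_n=K_1\times\dots\times K_n,\qquad C_n=\langle c_1,\dots,c_n\rangle\simeq(\Z/2)^n,
\]
\[
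G_n=\langle Q_n,\ x_1^{(n)},\dots,x_6^{(n)}\mid\text{each }x_j^{(n)}\text{ commutes with }C_n\rangle .
\]
Thus $G_0=\F_6$, and $G_n=(*_{Q_n/C_n}\F_6)\rtimes Q_n$. Inside $G_{n+1}$, the group $K_{n+1}$ and the elements $x_j^{(n+1)}$ generate a copy $P_{n+1}$ of $P$. It commutes with $C_n$ and meets it trivially.

Suppose embeddings $G_0\subset\dots\subset G_n$ have been defined. Choose $\ell_n\ge1$ such that each $x_j^{(i)}$ with $i\le n$ is a product of elements of $Q_n$ and at most $\ell_n$ of the letters $(x_1^{(n)})^{\pm1},\dots,(x_6^{(n)})^{\pm1}$. Let $t_1,\dots,t_6\in P_{n+1}$ be given by Proposition \ref{fold} for
\[
\varepsilon_n=2^{-n-10}/\ell_n .
\]
Define $G_n\to G_{n+1}$ to be the inclusion on $Q_n$ and to send $x_j^{(n)}$ to $t_j$. The kernel of $G_{n+1}\to Q_{n+1}$ is $*_{Q_n/C_n}P^0$, and on $*_{Q_n/C_n}\F_6$ our map is a free product of copies of the embedding $\F_6\to P^0$. So the map is injective. Moreover, $G_{n+1}$ is generated by $G_n$ and $K_{n+1}$.

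Let $G=\bigcup_nG_n$ and $A=\bigcup_nQ_n=\bigoplus_{n\ge1}K_n$. Regard $A$ also as a subgroup of the base of the wreath product $B=S_3\wr\Z$, and set
\[
\Lambda=G*_AB .
\]
\end{para}

\begin{lemma}\label{extend}
Consider a free cocycle action of $G$ on $N$, and let $\rho_A$ and $\rho_0$ be liftings of $A$ and $G_0$. Then $\rho_A$ extends to a lifting $\rho$ of $G$ with $\|\rho(x_j^{(0)})-\rho_0(x_j^{(0)})\|_2\le2^{-9}$ for all $j$.
\end{lemma}

\begin{proof}
Suppose $\rho_n$ is a lifting of $G_n$ that agrees with $\rho_A$ on $Q_n$. By \ref{finite}, $P_{n+1}$ has a free cocycle action on $N\cap\rho_A(C_n)'$. The unitaries $\rho_A(K_{n+1})$ and $V_j=\rho_n(x_j^{(n)})$ commute with $\rho_A(C_n)$, so Proposition \ref{fold} applies to them.

It yields a lifting of $P_{n+1}$ that commutes with $\rho_A(C_n)$, agrees with $\rho_A$ on $K_{n+1}$, and is within $\varepsilon_n$ of $\rho_n$ at each $x_j^{(n)}$. Its values at the $x_j^{(n+1)}$ commute with all of $\rho_A(C_{n+1})$. Together with $\rho_A|_{Q_{n+1}}$, it therefore defines a lifting $\rho_{n+1}$ of $G_{n+1}$.

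By the choice of $\ell_n$, we have $\|\rho_{n+1}(x_j^{(i)})-\rho_n(x_j^{(i)})\|_2\le2^{-n-10}$ for all $i\le n$. So $(\rho_n)$ converges pointwise on $G$, and its limit is the required lifting.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The group $\Lambda$ contains $G_0=\F_6$. It is generated by $G_0$ and $B$, so it is finitely generated.

Take a free cocycle action of $\Lambda$ on a II$_1$ factor. Since $B$ is amenable, it has a lifting [P18, Theorem 0.1]. By Lemma \ref{extend}, the restriction of this lifting to $A$ extends to $G$. Hence $\Lambda\in\VC$, and $L(\Lambda)$ embeds into $L(\F_2)$ by [P18, Corollary 4.4].

The infinite virtually free group $G_n$ is the fundamental group of a graph of groups with one vertex group $Q_n$ and six edge groups $C_n$. Its only non-zero $L^2$-Betti number is therefore
\[
\beta_1^{(2)}(G_n)=6\cdot2^{-n}-6^{-n}.
\]
For an increasing union one has $\beta_p^{(2)}(G)\le\liminf_n\beta_p^{(2)}(G_n)$ [L\"u02, Theorem 6.13]. So all $L^2$-Betti numbers of $G$ vanish. The same holds for the infinite amenable groups $A$ and $B$, and hence for $\Lambda$, by the Mayer--Vietoris sequence [L\"u02, Theorem 7.2]. A non-amenable group with $\beta_1^{(2)}=0$ is not treeable [G02]. Since subrelations of treeable equivalence relations are treeable [G00], we get $\Lambda\notin\ME$.

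Finally, let $\sigma$ be the Bernoulli action of $\Lambda$ on $N=L^\infty([0,1]^\Lambda)$. Its liftings are the maps $g\mapsto\omega_gu_g$, where $\omega$ is a $\mathbb T$-valued $1$-cocycle. Write $a_j=x_j^{(0)}$ and $\delta=2^{-9}$, and fix $h\in\U(N)$ with $\tau(h)=0$. Start from the lifting $g\mapsto u_g$ of $B$. Lemma \ref{extend} then gives a $1$-cocycle $\omega$ of $\Lambda$ with
\[
\|\omega_{a_1}-1\|_2\le\delta,\qquad\|\omega_{a_2}-1\|_2\le\delta,\qquad\|\omega_{a_3}-h\|_2\le\delta .
\]
Suppose $\omega_g=\chi(g)z^*\sigma_g(z)$ for a character $\chi$ and some $z\in\U(N)$. Put $z_0=z-\tau(z)$. On $L^2(N)\ominus\C$, the representation $\chi\sigma$ of $\langle a_1,a_2\rangle\simeq\F_2$ is a multiple of the regular representation. By Kesten's norm formula,
\[
(4-2\sqrt3)\,\|z_0\|_2^2\le\sum_{j=1,2}\|\chi(a_j)\sigma_{a_j}(z_0)-z_0\|_2^2\le2\delta^2 .
\]
So $\|z_0\|_2\le2\delta$, and hence $\|\omega_{a_3}-\chi(a_3)\|_2\le4\delta$. This gives $\sqrt2=\|h-\chi(a_3)\|_2\le5\delta$, a contradiction.
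\end{proof}

\begin{remarks}
$1^\circ$ Theorem \ref{C} rules out the equality of $\ME$ with either $\VC$ or $\Wl$. It does not address the equality $\VC=\Wl$. We have proved the inclusion $\ME\subset\VC$ only within the families of Corollary \ref{examples}$(d)$, and trivially for locally free groups.

$2^\circ$ Our construction of $\Lambda$ uses infinitely many relations and finite subgroups of unbounded order. We do not know whether a finitely presented, or torsion free, non-amenable group with $\beta_1^{(2)}=0$ can lie in $\VC$. In particular, we do not claim that the hypothesis in Theorem \ref{B}$(b)$ is necessary. The group $\F_2\times\Z$ is not in $\VC$ by [P18], but we cannot decide the case of a word hyperbolic group $\F_k\rtimes\Z$.
\end{remarks}

\end{document}
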